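# A non-amenable group without exotic C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite finitely generated group $\Gamma$ with $C^*(\Gamma)=\mathbb C\oplus C^*_r(\Gamma)$, where $C^*_r(\Gamma)$ is simple and exact. This answers negatively the question whether every non-amenable group has an exotic group C\*-algebra. It also shows that exactness of the full group C\*-algebra does not imply amenability.

## 1. Introduction

An *exotic group C\*-algebra* of a discrete group $G$ is a completion $A$ of $\mathbb CG$ for which the identity extends to non-injective surjections $C^*(G)\to A\to C^*_r(G)$. Whether every non-amenable group has one is recorded as open in [LS, §1], and a positive answer was expected [Wi]. Exotic algebras are known to exist for:

- non-amenable groups without property (T), by Echterhoff–Quigg [EQ, Remark 2.2];
- groups with a non-abelian free subgroup, by Brown–Guentner, Okayasu and Wiersma [BG, Ok, Wi];
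- non-amenable groups with rapid decay and the integrable Haagerup property, where Samei–Wiersma [SW] obtain a continuum from $\ell^p$-pseudofunctions;
- certain groups without free subgroups, where Gerasimova–Monod [GM] obtain uncountably many.

Krajczok, Samei, Siebenand and Skalski [KSSS] extended the pseudofunction construction to crossed products.

A second question is whether exactness of $C^*(G)$ forces amenability. Wassermann [Wa] showed that $C^*(F_2)$ is not exact. By Kirchberg's work the answer is yes for groups with the factorisation property, such as residually finite groups; see [Ki, BO]. To my knowledge the general case was open.

We answer both questions negatively. Let $\mathcal H$ be the class of non-elementary hyperbolic groups that are fundamental groups of finite aspherical complexes of dimension at most 2. These groups are torsion-free, and $F_2\in\mathcal H$.

**Theorem A.** *Every group in $\mathcal H$ has an infinite torsion-free quotient $\Gamma$ with property (T) such that:*

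1. *the trivial and regular representations give an isomorphism $C^*(\Gamma)\cong\mathbb C\oplus C^*_r(\Gamma)$;*
2. *$C^*_r(\Gamma)$ is simple and has a unique tracial state;*
3. *$C^*_r(\Gamma)$ is exact.*

**Corollary.** *The non-amenable group $\Gamma$ has no exotic group C\*-algebra, and $C^*(\Gamma)$ is exact. Every non-trivial irreducible unitary representation of $\Gamma$ is weakly equivalent to the regular one, so the primitive dual of $\Gamma$ has two points.*

Write $\lambda_G$ for the regular representation. Let $\|a\|_{G,0}$ be the supremum of $\|\pi(a)\|$ over unitary representations $\pi$ of $G$ without non-zero invariant vectors. We use the same symbol for an element of a group ring and for its images in quotients. Theorem A follows by iterating the next result.

**Theorem B.** *Let $G\in\mathcal H$ have a finite symmetric generating set $S$. Let $E\subset G$ and $\mathcal F\subset\mathbb CG$ be finite, and let $\varepsilon>0$. There are a quotient $\bar G\in\mathcal H$ of $G$ with property (T) and a number $K$ such that:*

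1. *$G\to\bar G$ is injective on $E$;*
2. *$\|a\|_{\bar G,0}\le\|\lambda_G(a)\|+\varepsilon$ for all $a\in\mathcal F$;*
3. *every finite $A\subset\bar G$ has a partition in which at most $\varepsilon|A|$ edges of $\mathrm{Cay}(\bar G,S)$ join different parts, and each part spans a copy of an induced subgraph of $\mathrm{Cay}(G,S)$ with at most $K$ vertices.*

For example, there are infinite hyperbolic groups $\bar G=\langle s_1,\dots,s_k\rangle$ with $\|\sum_i(s_i+s_i^{-1})\|_{\bar G,0}\le2\sqrt{2k-1}+\varepsilon$. By Kesten's bound, the constant $2\sqrt{2k-1}$ is optimal.

**Method and credit.** From [KSSS] and [SW] we take the idea of controlling C\*-norms through convolution norms on $\ell^p$, which tend to the reduced norm as $p\to2$. Here this idea enters in one interpolation estimate, and we remove constant losses by taking powers. An $\ell^p$-pseudofunction bound with $p<2$ gives decay with an exponent $\theta>1/2$. Random relations turn this decay into a bound in the *full* C\*-norm. The inequality $p<2$ is exactly what keeps these relations below the critical density $1/2$.

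Randomly labelled graphs as relators are due to Gromov [Gr]. Our weighting of first-moment bounds by multiplicities follows Ollivier [Ol]. Sums of squares as certificates of spectral gap come from Żuk and Ozawa [Zu, Oz2], and limits of hyperbolic quotients from Gromov and Olshanskii [Os].

## 2. Tools

Let $G$ be torsion-free, non-elementary and hyperbolic. Fix a word metric, with balls $B_r$ and growth rate $h=\lim r^{-1}\log|B_r|>0$. We use the following known facts. Powers of functions are convolution powers.

**(H1)** $e^{hr}\le|B_r|\le Ce^{hr}$ [Co].

**(H2)** A coset of the centraliser of a non-trivial element meets $B_r$ in at most $C(r+1)$ points. Indeed, these centralisers are cyclic and translation lengths are bounded below [BH, III.Γ.3].

**(H3)** If $f$ is supported in $B_r$, then $\|\lambda_G(f)\|\le C(1+r)^C\|f\|_2$ (rapid decay [dH1]).

**(H4)** Let $\nu\ge0$ be symmetric, with finite generating support and $\|\lambda_G(\nu)\|<1\le\|\nu\|_1$. Then $\Phi=\sum_{k\ge0}\nu^k$ satisfies $\Phi(xy)\le C_\nu\Phi(x)\Phi(y)$ whenever $|xy|=|x|+|y|$ (Ancona's inequality; see [Go, Theorem 2.3]).

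**(H5)** If $a\in\mathbb CG$ and $a(1)=0$, then convex combinations of conjugates of $a$ can have arbitrarily small reduced norm (Powers averaging [dH1, dH2]).

We also use the Gromov–Papasoglu local-to-global principle [Pa], [Ol, Appendix A].

**(LG)** For every $C_1$ there are $A_0,C_2\ge1$ with the following property. Suppose that, in a finite presentation with relators of length at most 3, every null word $W$ of area at most $A_0$ has area at most $C_1|W|$. Then every null word $W$ has area at most $C_2|W|$.

### Random clique quotients

Let $G\in\mathcal H$. Use the word metric of a finite symmetric set $\Sigma$ that contains $1$ and the generators of a finite aspherical presentation of $G$. Fix an integer $L\ge1$ and numbers $\beta,\gamma>0$ with
$$\kappa:=\tfrac12-\beta-\tfrac\gamma3>0.$$

For each large integer $R$, let $\Theta$ be a disjoint union of complete graphs, called *cliques*. Each clique is assigned an integer *radius* $r\in[R,LR]$. At most $e^{\gamma hr}$ cliques have radius $r$, and each of them has at most $e^{\beta hr}$ vertices.

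Every oriented edge $e$ has a random label $s(e)\in B_{r(e)}$, where $r(e)$ is the radius of its clique. The reverse edge $\bar e$ has label $s(e)^{-1}$. We assume only that, for distinct unoriented edges $e_1,\dots,e_j$ and any $g_1,\dots,g_j\in G$,
$$\mathbb P\bigl(s(e_i)=g_i\text{ for all }i\le j\bigr)\le\prod_{i\le j}\frac2{|B_{r(e_i)}|}.\tag{1}$$
Let $\bar G$ be the quotient of $G$ by the labels of all closed paths in $\Theta$. For $F\subset A\subset\bar G$, let $\partial_AF$ be the set of edges of $\mathrm{Cay}(\bar G,\Sigma)$ between $F$ and $A\setminus F$.

**Theorem C.** *For every $\varepsilon>0$ there is $\rho$, independent of $R$, such that the following hold with probability tending to 1 as $R\to\infty$.*

- *(a) $\bar G\in\mathcal H$.*
- *(b) No non-trivial element of $G$ of length less than $\kappa R$ becomes trivial in $\bar G$.*
- *(c) Every non-empty finite $A\subset\bar G$ has a non-empty subset $F$ of diameter at most $\rho$ with $|\partial_AF|\le\varepsilon|F|$.*

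Sections 3–5 deduce Theorems B and A from Theorem C, which is proved in Sections 6–8.

## 3. Cliques as sums of squares

**Lemma 1.** *Let $0<\beta<1/2$ and $\gamma>1-2\beta$, and let $r$ be large. Let $f=f^*$ be supported in $B_r$, with $\sum_gf(g)=0$ and $\|f\|_\infty\le1$. There is a family of at most $e^{\gamma hr}$ cliques of radius $r$, each with $N=\lfloor e^{\beta hr}\rfloor$ vertices, and a random labelling satisfying (1), with the following property. With probability at least $1-e^{-r}$,*
$$\|f\|_{C^*(\bar G)}\le Ce^{(1-\beta)hr}$$
*in every quotient $\bar G$ of $G$ in which all closed paths have trivial label. Neither $C$ nor the threshold for $r$ depends on $f$.*

*Proof.* Put $n=|B_r|$. On a clique with vertices $1,\dots,N$, set $\zeta_x=e^{2\pi ix/N}$ and $\omega_{xy}=\bar\zeta_x\zeta_y$. Label the edges independently, with
$$\mathbb P(s_{xy}=g)=\frac{1+\operatorname{Re}(\bar\omega_{xy}f(g))}n\qquad(g\in B_r).$$
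This is a probability distribution bounded by $2/n$. It is consistent with $s_{yx}=s_{xy}^{-1}$ because $f=f^*$.

Let $Q=\sum_{x\ne y}\omega_{xy}s_{xy}\in\mathbb CG$. In $\bar G$ we have $s_{xy}=s_{1x}^{-1}s_{1y}$, where $s_{11}=1$. Hence in $\mathbb C\bar G$,
$$N+Q=\Bigl(\sum_x\zeta_xs_{1x}\Bigr)^*\Bigl(\sum_x\zeta_xs_{1x}\Bigr)\ge0.\tag{2}$$
Since $\sum_{x\ne y}\omega_{xy}=\sum_{x\ne y}\omega_{xy}^2=-N$, the coefficients of $Q$ sum to $-N$, and
$$n\,\mathbb EQ(g)=\tbinom N2f(g)-N-\tfrac N2\overline{f(g)}\qquad(g\in B_r).$$

Fix $\gamma'\in(1-2\beta,\gamma)$. Take $J=\lceil e^{\gamma'hr}\rceil$ independent cliques, with associated elements $Q_j$. Put $T=J\binom N2$ and
$$\tilde f=\frac nT\sum_{j=1}^JQ_j+\frac2{N-1}1_{B_r}.$$
Then $\tilde f$ is self-adjoint, its coefficients sum to zero, and $|\mathbb E\tilde f(g)-f(g)|\le1/(N-1)$. By (2), $\tilde f\ge-4n/(N-1)$ in $C^*(\bar G)$.

Up to a constant, $\tilde f(g)$ is a sum of $T$ independent variables. Each is bounded by $2n/T$ and is non-zero with probability at most $4/n$. Bernstein's inequality therefore gives $\|f-\tilde f\|_\infty\le1/2$, except with probability $4ne^{-cT/n}$ for an absolute $c>0$. By (H1), $T/n$ grows exponentially in $r$.

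Set $f_0=f$, and repeat the construction with fresh cliques for $f_{i+1}=2(f_i-\tilde f_i)$. If a round fails, continue with the zero function. After $q=\lceil\log_2n\rceil$ successful rounds,
$$f=\sum_{i<q}2^{-i}\tilde f_i+2^{-q}f_q,\qquad\|2^{-q}f_q\|_1\le1.$$
Thus $f\ge-8n/(N-1)-1$ in $C^*(\bar G)$. Doing the same for $-f$ gives the norm bound.

We used $2qJ\le e^{\gamma hr}$ cliques, and the total failure probability is at most $e^{-r}$. Conditionally on all earlier labels, each label takes any given value with probability at most $2/n$. This gives (1). ∎

## 4. Proof of Theorem B

Enlarge $S$ so that it contains $1$ and the generators of a finite aspherical presentation. Add to $\mathcal F$ the element
$$\mu=\tfrac12\Bigl(1+|S|^{-1}\sum_{s\in S}s\Bigr).$$
Put $t_a=\|\lambda_G(a)\|+\varepsilon$. As $G$ is non-amenable, we may decrease $\varepsilon$ so that $t:=t_\mu<1$.

**Step 1: a pseudofunction bound.** Let $b_a=(a^*a/t_a^2)^m$. As $m\to\infty$, its $\ell^2$-norm decays exponentially, while the radius of its support grows at most linearly. Let $|b_a|$ denote the pointwise absolute value. By (H3), we can fix a large $m$ and a small $\eta>0$ so that
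$$\nu=\sum_{a\in\mathcal F}|b_a|+\eta1_S$$
has $\varrho:=\|\lambda_G(\nu)\|<1$. The function $\nu$ is symmetric, and $\|\nu\|_1\ge\|b_\mu\|_1>1$.

By the Riesz–Thorin theorem, convolution by $\nu$ on $\ell^p(G)$ has norm at most $\|\nu\|_1^{2/p-1}\varrho^{2-2/p}$. This is less than 1 for some $p\in(1,2)$. Consequently
$$\Phi=\sum_{k\ge0}\nu^k\in\ell^p(G),\qquad|b_a^k(g)|\le\nu^k(g)\le\min\{\Phi(g),\varrho^k\}.\tag{3}$$

**Step 2: an adapted word metric.** Fix $\theta\in(1/2,1/p)$. For small $\alpha>0$ put
$$\Sigma_0=\{g:\Phi(g)\ge\alpha\},\qquad\Sigma=\Sigma_0S\cup S\Sigma_0.$$
Then $\Sigma$ is symmetric, contains $S\cup\Sigma_0$, and has $O(\alpha^{-p})$ elements. Let $C_\nu$ be the constant of (H4) for the $S$-metric. Since $p\theta<1$, we can fix $\alpha$ with $C_\nu\alpha\le|\Sigma|^{-\theta}$.

Cut an $S$-geodesic word for $g$ into blocks, each the shortest prefix of the remaining word that is not in $\Sigma_0$. This gives $j$ blocks in $\Sigma\setminus\Sigma_0$, followed by a remainder in $\Sigma_0$. Thus $|g|_\Sigma\le j+1$, and (H4) gives $\Phi(g)\le(C_\nu\alpha)^j\|\Phi\|_\infty$.

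From now on use the $\Sigma$-metric. Its growth rate satisfies $e^h\le|\Sigma|$, so
$$\Phi(g)\le Ce^{-\theta h|g|}.\tag{4}$$

**Step 3: the quotient.** Choose $\beta\in(1-\theta,1/2)$ and $\gamma$ with $1-2\beta<\gamma<\frac32(1-2\beta)$. Then $\kappa>0$. Fix an integer $k_0$ with $e^h\varrho^{k_0}<1$, and let $k=k_0R$. For $a\in\mathcal F$ and $s\in S$ write
$$(1-s)b_a^k(1-s)^*=\sum_{r\le LR}f_r,\qquad f_r=(1-s)\,b_{a,r}\,(1-s)^*,$$
where $b_{a,r}$ is the restriction of $b_a^k$ to the sphere of radius $r-2$. The integer $L$ is independent of $R$.

By (3), $\sum_{r<R}\|f_r\|_1\le4|B_R|\varrho^k\to0$. Each $f_r$ is self-adjoint, is supported in $B_r$, and has sum zero. By (3) and (4), $\|f_r\|_\infty\le Ce^{-\theta hr}$.

Apply Lemma 1 independently to the normalised $f_r$, for all $a$, $s$ and $r\in[R,LR]$. Use a slightly smaller $\gamma$ there, so that the union $\Theta$ of all the cliques satisfies the hypotheses of Theorem C. With probability tending to 1,
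$$\sum_{r\ge R}\|f_r\|_{C^*(\bar G)}\le C\sum_{r\ge R}e^{(1-\beta-\theta)hr}\longrightarrow0.$$
So for any prescribed $\tau>0$ and all large $R$, there is a quotient $\bar G$ satisfying the conclusions of Theorem C and
$$\|(1-\pi(s))\pi(b_a)^{k/2}\|\le\tau$$
for all $a\in\mathcal F$, $s\in S$ and all unitary representations $\pi$ of $\bar G$. In particular,
$$\|\xi-\pi(s)\xi\|\le\tau\|\xi\|\quad\text{whenever }\xi\in\operatorname{ran}1_{[1,\infty)}(\pi(b_a)).\tag{5}$$

For large $R$, Theorem C(b) gives assertion 1. Repeatedly removing the sets in Theorem C(c) partitions any finite $A$ into parts of diameter at most $\rho$, cutting at most $\varepsilon|A|$ edges. By (b), each part lifts to $G$ with the same induced $S$-graph. This gives assertion 3.

**Step 4: spectral gap.** Fix an integer $n\ge8/(1-t)$, put $U=2|S|n^2$, and prescribe $\tau<1/(8U)$. By (5) for $a=\mu$, the spectrum of $\mu$ in $C^*(\bar G)$ lies in $[0,t]\cup[1-\tau,1]$. Therefore
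$$1-\mu^n\le\frac{1-\mu}{1-t}+n\tau.\tag{6}$$

Suppose that some $x\in[1-\tau,1)$ is in the spectrum. Choose a state $\varphi$ with $\varphi(\mu^j)=x^j$ for all $j$, and put $\psi(g)=(1-\operatorname{Re}\varphi(g))/(1-x)$. Then $\psi$ is conditionally negative definite, $\sqrt\psi$ is subadditive, and
$$\sum_g\mu(g)\psi(g)=1,\qquad\sum_g\mu^n(g)\psi(g)=\frac{1-x^n}{1-x}\ge\frac n2.$$
The first identity gives $\psi\le2|S|$ on $S$, so $\psi\le U$ on the support of $\mu^n$.

By Schoenberg's theorem, $e^{-\psi/U}$ defines a state. Apply it to (6), using $u/2\le1-e^{-u}\le u$ for $u\in[0,1]$. We get
$$\frac n4\le\frac1{1-t}+n\tau U<\frac n4,$$
a contradiction. Thus the spectrum of $\mu$ lies in $[0,t]\cup\{1\}$. So $\bar G$ has property (T), and $\|\mu\|_{\bar G,0}\le t$.

Since $\tau<1-t$, a representation $\pi$ without invariant vectors has no non-zero vector with $\|\xi-\pi(s)\xi\|\le\tau\|\xi\|$ for all $s\in S$. By (5), $\|\pi(b_a)\|\le1$, that is, $\|\pi(a)\|\le t_a$. This is assertion 2. ∎

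## 5. Proof of Theorem A

Let $G_0\in\mathcal H$ have a finite symmetric generating set $S$. Enumerate $\mathbb Q(i)[G_0]$ as $a_1,a_2,\dots$, and put $\varepsilon_n=2^{-n}$. Given $G_n\in\mathcal H$, choose for each $j\le n$:

- a finitely supported unit vector $\xi_j\in\ell^2(G_n)$ with $\|a_j\xi_j\|_2\ge\|\lambda_{G_n}(a_j)\|-\varepsilon_n$;
- a convex combination $a_{j,n}$ of conjugates of $a_j-\operatorname{tr}_{G_n}(a_j)1$ with $\|\lambda_{G_n}(a_{j,n})\|\le\varepsilon_n$, using (H5).

Here $\operatorname{tr}$ is the canonical trace. Let $E_n\subset G_n$ be a finite set with at least $n$ elements. Require it to contain $1$, the image of $E_{n-1}$, and the supports of $a_j$, $\xi_j$ and $a_j\xi_j$ for $j\le n$. Apply Theorem B to $E_n$, $\{a_j,a_{j,n}:j\le n\}$ and $\varepsilon_n$. This gives $G_{n+1}$ and $K_n$.

Let $\Gamma$ be the direct limit. It is torsion-free and has property (T). Each $E_n$ injects into it, so it is infinite, and hence non-amenable.

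**(1)** For $n\ge j$,
$$\|a_j\|_{\Gamma,0}\le\|a_j\|_{G_{n+1},0}\le\|\lambda_{G_n}(a_j)\|+\varepsilon_n\le\|\lambda_\Gamma(a_j)\|+2\varepsilon_n.$$
So every representation of $\Gamma$ without invariant vectors is weakly contained in $\lambda_\Gamma$. Hence $C^*(\Gamma)\to\mathbb C\oplus C^*_r(\Gamma)$ is injective. It is surjective because the trivial representation does not factor through $C^*_r(\Gamma)$.

**(2)** For $n\ge j$ we have $\operatorname{tr}_{G_n}(a_j)=\operatorname{tr}_\Gamma(a_j)$ and $\|\lambda_\Gamma(a_{j,n})\|\le\|a_{j,n}\|_{G_{n+1},0}\le2\varepsilon_n$. By density, the closed convex hull of the conjugates of any $x\in C^*_r(\Gamma)$ contains $\operatorname{tr}(x)1$. This gives uniqueness of the trace. Since $\operatorname{tr}$ is faithful, it also gives simplicity.

**(3)** Fix $n$. The graph spanned by a finite $A\subset\Gamma$ is a copy of an induced subgraph of $\mathrm{Cay}(G_m,S)$ for some $m>n$. Apply Theorem B(3) successively, descending from $G_m$ to $G_n$. This partitions $A$ into parts of size at most $K_n$, cutting at most $2^{1-n}|A|$ edges.

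Thus the finite subgraphs of $\mathrm{Cay}(\Gamma,S)$ form a hyperfinite family. Elek [El] proved that a bounded-degree graph with this property has property A. Hence $C^*_r(\Gamma)$ is exact [Oz1]. ∎

## 6. Diagrams of bounded size

We now prove Theorem C. Fix an integer $\delta\ge1$ such that geodesic triangles in $\mathrm{Cay}(G,\Sigma)$ are $\delta$-thin. For each $g\ne1$ fix a geodesic word $[g]$, with $[g^{-1}]=[g]^{-1}$. Let $[1]$ be the one-letter word $1$, which we also regard as geodesic.

Let $Y$ be a $K(G,1)$ with a chosen based loop for each letter. Inverse letters have inverse loops, and the loop for $1$ is constant. Map each edge $e$ of $\Theta$ to $Y$ by the word $[s(e)]$. Form $Z$ by attaching to $Y$, for each clique, a full simplex along its 1-skeleton. Then $\pi_1Z=\bar G$, and the homotopy type of $Z$ does not depend on the choices.

### Reduced diagrams

A *diagram* is a map $\phi:P\to Y$, where $P$ is an oriented sphere with finitely many open discs removed. Its boundary circles are of two kinds:

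- at most one *outer* circle, which spells a word $w=[g_1]\cdots[g_\ell]$;
- *holes*, which spell the labels of specified closed paths $c_1,\dots,c_k$ in $\Theta$.

The *size* $m$ is the total number of edges in the paths $c_i$. We write $|w|$ for the number of letters of $w$. If there is no outer circle, the diagram is *spherical*, and we set $\ell=|w|=0$. Filling its holes inside the simplices then gives a map $S^2\to Z$.

A *cancelling arc* is a properly embedded arc with trivial label in $G$ that joins the initial point of an occurrence of some $e$ to the terminal point of an occurrence of $\bar e$. A diagram is *reduced* if each $c_i$ is non-empty and cyclically without backtracking, and there is no cancelling arc. In a reduced diagram $k\le m/3$.

**Lemma 2.** *The outer word of a diagram of size $m$ is the outer word of a reduced diagram of size at most $m$. If no reduced spherical diagram has size in $[1,M]$, then all spherical diagrams of size at most $M$ are null-homotopic in $Z$.*

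*Proof.* Remove backtracks by homotopy, and cap holes whose paths are empty. If there is a cancelling arc, homotope $\phi$ to be constant near it and cut along it. Its ends lie over the same vertex of $\Theta$, so the new boundary circles spell closed paths. One of them contains $\bar ee$, which we delete. This gives one or two diagrams, each of smaller size. Keeping the one with the outer circle proves the first claim by induction.

Now let the diagram be spherical. If the arc joins different holes, the two filled holes and a strip along the arc form a disc that factors through one simplex. The new sphere is then homotopic to the old one. If the arc joins a hole to itself, choose the filling of that hole to be constant along a chord between the ends of the arc. The old sphere then factors through the wedge of the two new ones. Since $\pi_2Y=0$, the second claim follows by induction. ∎

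### Cuts and bands

Fix $M$. In the rest of this section, implied constants may depend on $M$ and the fixed data, but not on $R$ or the labelling. Consider a reduced diagram with $m\ge1$ and $\ell+m\le M$.

A *cut* consists of a finite graph $T\subset P$ and a homotopy of $\phi$ relative to $\partial P$, such that:

- $T$ meets $\partial P$ only at endpoints of letters;
- $T\cup\partial P$ becomes a tree when each boundary circle is collapsed to a point;
- after the homotopy, each edge of $T$ spells one letter.

Take a cut with the fewest edges. It has no free ends, so it is a union of at most $2k$ *bridges*. These are the maximal arcs whose interior vertices have valence two and lie off $\partial P$. By minimality, bridges spell geodesic words.

Cutting $P$ along $T$ gives a disc, whose boundary lifts to a geodesic polygon $\Pi$ in $\mathrm{Cay}(G,\Sigma)$. The sides of $\Pi$ are two copies of each bridge, together with subwords of the words $[g_i]$ and $[s(e)]$. There are at most $\ell+m+8k\le4(\ell+m)$ sides.

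Triangulate $\Pi$ by geodesic diagonals. At each corner of each triangle, pair the successive edges of the two adjacent sides, up to the Gromov product. At most one edge on each side is left unpaired. Following these pairings across the diagonals pairs off all but $O(1)$ letters of $\Pi$.

The dual graph of the triangulation is a tree. So all pairs joining two given sides cross the same diagonals, and they form a *band*. A band consists of two subpaths of equal length, matched in opposite directions along $\Pi$, whose corresponding vertices are at distance at most $D=O(1)$. Enlarge $D$ so that every vertex on a side of $\Pi$ is within $D$ of a vertex on another side.

**Lemma 3.** *(a) Only $O(1)$ letters of $\partial P$ are paired with letters of bridges.*

*(b) There is a diagram with the same boundary data, not necessarily reduced, that has a minimal cut whose bridges all have length $O(1)$.*

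*Proof.* Call a vertex $v$ of a bridge *deep* if it is more than $D$ steps from both ends. Suppose that a copy of a deep vertex $v$ in $\Pi$ is within distance $D$ of a copy of a vertex $v'$ of $T\cup\partial P$. We claim that $v'$ lies on the same bridge, at most $D$ steps from $v$.

If not, add a chord across the disc between these copies, with at most $D$ edges. If $v'$ is on the bridge, delete the part of the bridge between $v$ and $v'$. Otherwise, note that removing the open bridge splits $T\cup\partial P$ into two components. Delete the part of the bridge between $v$ and the component containing $v'$. In both cases we get a cut with fewer edges. This proves the claim, and (a) follows.

For (b), minimise the number of edges also over all maps $\phi$ with the given boundary values. A copy of a deep vertex $v$ is within $D$ of another side. By the claim, this side is the other copy of its bridge, and the two copies of $v$ are within $2D$. So the label $z_v$ of the part of $\Pi$ between them, taken around a fixed end of the bridge, lies in $B_{2D}$.

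If $z_v=z_{v'}$ for distinct deep vertices of one bridge, delete the letters between them from both copies of the bridge. The boundary word of the disc is still trivial in $G$. This gives a diagram with the same boundary and a smaller cut, a contradiction. So each bridge has at most $|B_{2D}|$ deep vertices. ∎

### The counting argument

**Proposition 4.** *For fixed $M$, with probability tending to 1, every reduced diagram with $\ell+m\le M$ satisfies $|w|\ge\kappa mR$.*

*Proof.* Assume $m\ge1$, and take a minimal cut and its bands. Let $e_1,\dots,e_n$ be the distinct unoriented edges used by the holes, each given an orientation. Order them so that their multiplicities satisfy $m_1\ge\dots\ge m_n$, and put $m_{n+1}=0$.

Write $r_i=r(e_i)$ and $\Lambda=\sum_im_ir_i\ge mR$. Let $l_i\le r_i$ be the length of $[s(e_i)]$, and let $x_i(u)\in G$ be its prefix of length $u$.

A band between occurrences of $e_i$ and $e_j$, in either orientation, gives an interval $I$, a map $\sigma(u)=c\pm u$, and an element $z\in G$ with
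$$d\bigl(x_i(u),z\,x_j(\sigma(u))\bigr)\le D\qquad(u\in I).\tag{7}$$
Moreover,
$$z\ne1\quad\text{if }i=j\text{ and }\sigma\text{ is a translation}.\tag{8}$$
Indeed, bands reverse the boundary orientation, so in this case one occurrence is $e_i$ and the other is $\bar e_i$. Join the midpoints of two paired letters by a chord across the disc. Slide its ends along $\partial P$ to position $u=0$ in both occurrences. The resulting embedded arc has label $z$, and it would be a cancelling arc if $z=1$.

The *pattern* of the diagram records the following data:

- the paths $c_i$, as words in the symbols $e_j,\bar e_j$;
- which endpoints of the $e_j$ coincide, and which $e_j$ lie in the same clique;
- the numbers $r_j$ and $l_j$;
- the positions of all bands having both sides on holes.

There are $R^{O(1)}$ patterns.

**Free letters.** Order the letter positions $(i,u)$, $1\le u\le l_i$, lexicographically. Call a position *tied* if one of its occurrences is paired with an occurrence of the same or an earlier position. Otherwise call it *free*. Let $f_i$ be the number of free positions in the $i$-th word.

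By Lemma 3(a), with $O(1)$ exceptions, an occurrence of a free position is paired either with a letter of $w$ or with a later position, which is then tied. Hence $\sum m_if_i\le\sum m_i(l_i-f_i)+|w|+O(1)$, and so
$$\sum_im_if_i\le\tfrac12(\Lambda+|w|)+O(1).\tag{9}$$

**Counting labels.** Fix a pattern. Let $\Omega_j\subset G^j$ be the set of tuples with the prescribed word lengths that satisfy (7) and (8), for suitable elements $z$, for all bands involving only indices at most $j$. We claim that
$$|\Omega_j|\le\exp\Bigl(h\sum_{i\le j}f_i+O(\sqrt R)\Bigr).\tag{10}$$

Fix the first $i-1$ labels. Subdivide $[0,l_i]$ at all endpoints of band intervals. For each band from the $i$-th word to itself with $\sigma(u)=c-u$, also subdivide at $\lfloor c/2\rfloor$ and $\lceil c/2\rceil$. There are $O(1)$ resulting intervals $[a,b]$. Each is entirely free, or entirely tied through one band.

We bound the number of choices of $x_i(b)$ given $x_i(a)$. By thinness, $x_i(a)$ determines each $x_i(u)$ with $u\le a$ up to $O(1)$ choices.

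*Case 1: the interval is free, or has length one.* By (H1) there are $O(e^{h(b-a)})$ choices.

*Case 2: its partner lies in an earlier word, or in $[0,a]$.* The prefixes at both ends of the partner have $O(1)$ choices. Then (7) at $u=a$ leaves $O(1)$ choices for $z$, and (7) at $u=b$ leaves $O(1)$ choices for $x_i(b)$.

These cases cover all reflections. It remains to treat a band from the $i$-th word to itself with $\sigma(u)=u-t$ and $t\ge0$.

*Case 3: $t>\sqrt R$.* Subdivide $[a,b]$ into $O(\sqrt R)$ intervals of length at most $t$, and apply Case 2 to each. There are $e^{O(\sqrt R)}$ choices.

*Case 4: $t\le\sqrt R$.* By (7) and (8), the elements $x_i(a)^{-1}zx_i(a)$ and $x_i(b)^{-1}zx_i(b)$ are non-trivial and lie in $B_{D+t}$. There are $e^{O(\sqrt R)}$ choices for this pair. Each choice confines $x_i(a)^{-1}x_i(b)$ to a coset of a centraliser, which leaves $O(R)$ choices by (H2).

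Multiplying these bounds proves (10).

**The union bound.** Let
$$a_j=\gamma\sum_{\mathcal K}r(\mathcal K)+\beta\sum_vr(v),$$
where the sums run over the cliques and the vertices met by $e_1,\dots,e_j$, and $r(v)$ is the radius of the clique of $v$. These $j$ edges can be placed in $\Theta$ in at most $e^{ha_j}$ ways. By (1), (H1) and (10), the pattern occurs with probability at most
$$\exp\Bigl(ha_j-h\sum_{i\le j}(r_i-f_i)+O(\sqrt R)\Bigr).$$
There are only polynomially many patterns. So, with probability tending to 1, every pattern that occurs satisfies
$$\sum_{i\le j}(r_i-f_i)\le a_j+\kappa R/4\qquad\text{for all }j.\tag{11}$$

Three consecutive edges of a closed non-backtracking path in a simple graph are distinct. So one edge accounts for at most a third of the edge occurrences in its clique. Also, the multiplicity of an edge at $v$ is at most the number of passages through $v$, because each passage uses two different edges. Therefore
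$$\sum_j(m_j-m_{j+1})a_j=\gamma\sum_{\mathcal K}r(\mathcal K)\max_{e_i\subset\mathcal K}m_i+\beta\sum_vr(v)\max_{e_i\ni v}m_i\le\Bigl(\frac\gamma3+\beta\Bigr)\Lambda.$$
Multiply (11) by $m_j-m_{j+1}$ and sum over $j$. This gives
$$\Lambda-\sum_im_if_i\le\Bigl(\frac\gamma3+\beta+\frac\kappa4\Bigr)\Lambda.$$
With (9), we obtain $|w|\ge\frac32\kappa\Lambda-O(1)\ge\kappa mR$ for large $R$. ∎

## 7. Proof of Theorem C(a) and (b)

Present $\bar G$ on the generating set $B_{LR}$. The *old* relators are all words of length at most 3 that are trivial in $G$; for large $R$ they present $G$. The *new* relators are the labels of the triangles of $\Theta$.

Put $C_1=20(1+L/\kappa)$, and take $A_0,C_2$ from (LG). An isoperimetric constant $C_2$ for a presentation with relators of length at most 3 bounds the hyperbolicity constant of its Cayley graph. So there is $d\ge1$, depending only on $C_2$, such that the Rips complex with parameter $d$ of any such Cayley graph is contractible [BH, III.H.2.9 and III.Γ.3.23]. Set
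$$A_1=20dC_2,\qquad M=4(A_0+C_2+A_1).$$
These constants are independent of $R$. From now on, assume that $R$ is large and that the conclusion of Proposition 4 holds for this $M$.

**Old words.** If $n\le4M$, a word of length $n$ that is trivial in $G$ has area at most $3n$. To see this, first halve each generator, using $n$ relators. This gives a loop of $2n$ points of $G$ with steps of $\Sigma$-length at most $LR/2+1$.

Now repeatedly delete a point farthest from the initial point. By the four-point inequality, each deletion increases the maximal step by at most $O(\delta)$. As $n$ is bounded and $R$ is large, all steps stay in $B_{LR}$. So each deletion costs one old relator.

**Hyperbolicity.** Let $W=g_1\cdots g_\ell$ be a null word of area at most $A_0$. We show that its area is at most $C_1\ell$, and we may assume $\ell\le A_0$.

In $G$, the word $W$ is a product of at most $A_0$ conjugates of new relators. So $[g_1]\cdots[g_\ell]$ is the outer word of a diagram of size at most $3A_0$. By Lemma 2 we may take it reduced, of size $m$. Proposition 4 gives $\kappa mR\le\ell LR$, so $m\le L\ell/\kappa$.

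If $m=0$, use the bound for old words. Otherwise, Lemma 3(b) gives a polygon with at most $4(\ell+m)$ sides, all in $B_{LR}$. Fill it with at most $12(\ell+m)$ old relators. At most $4k$ more relators reassemble the generators subdivided by the cut. Each $c_i$ is filled by a fan of at most $|c_i|$ triangles in its clique. So $W$ has area at most $20(\ell+m)\le C_1\ell$.

By (LG), every null word $W$ has area at most $C_2|W|$. In particular, $\bar G$ is hyperbolic.

**Injectivity.** Suppose that $1\le|g|<\kappa R$ and that $g$ is trivial in $\bar G$. As a one-letter word, $g$ has area at most $C_2$. So $[g]$ is the outer word of a reduced diagram of size $m\le3C_2$. Proposition 4 forces $m=0$, so $g=1$ in $G$, a contradiction. This proves (b).

**Asphericity.** Choose $Y$ so that its 2-skeleton is the presentation complex of the old relators. Up to homotopy of the attaching maps, the 2-skeleton $X$ of the universal cover $\tilde Z$ is then the Cayley complex of our presentation of $\bar G$.

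Consider a sphere in $X$ made of at most $A_1$ cells. Deleting its new cells gives a spherical diagram of size at most $3A_1$. By Proposition 4, no reduced spherical diagram has size in $[1,M]$. By Lemma 2, the sphere is null-homotopic in $\tilde Z$.

Let $\mathcal P$ be the contractible Rips complex with parameter $d$ on the vertices of $X$. Let $\iota:X\to\mathcal P$ fix the vertices and map each cell into the simplex spanned by its vertices.

Define $\chi:\mathcal P^{(3)}\to\tilde Z$ as follows. Send edges to geodesics, and triangles to van Kampen diagrams of area at most $3dC_2$. The boundary of a tetrahedron then has at most $12dC_2\le A_1$ cells, so $\chi$ extends over it.

The inclusion $X\to\tilde Z$ is homotopic to $\chi\iota$. Over an edge, use a van Kampen diagram of area at most $2C_2$. Over a 2-cell, we must then fill a sphere with at most $1+6C_2+3dC_2\le A_1$ cells, which is possible. Since $\iota$ is null-homotopic in $\mathcal P^{(3)}$, we conclude that $\pi_2Z=0$.

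Now take instead for $Y$ the complex of a finite aspherical presentation of $G$. Add generators with defining relators so that its generators represent the elements of $\Sigma$. Replace each simplex by the union of its triangles through one fixed vertex. This union is contractible and contains the 1-skeleton. (Cliques with fewer than three vertices can be ignored.)

We obtain a finite 2-complex $Z_0\simeq Z$ with $\pi_2Z_0=0$, so $Z_0$ is aspherical. Thus $\bar G$ is torsion-free. By (b) it is non-abelian, hence non-elementary. This proves (a). ∎

## 8. Proof of Theorem C(c)

All distances now refer to $\Sigma$. Use cellular chains of $\tilde Z_0$ over $\mathbb F_2$, and let $|c|$ be the size of the support of a chain. Call a 2-cell *old* if it lies over $Y$, and *new* otherwise.

Since $\tilde Z_0$ is contractible and 2-dimensional, each 1-cycle $z$ has a unique filling $c_{\rm old}(z)+c_{\rm new}(z)$, which depends linearly on $z$. There is $C_3$, independent of $R$, with
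$$|c_{\rm old}(z)|+R\,|c_{\rm new}(z)|\le C_3|z|.\tag{12}$$

To prove this, decompose $z$ into edge-disjoint closed paths. A closed path of length $n<\kappa R$ is trivial in $G$, and is filled by $O(n)$ old cells.

A longer one splits into $O(n/R)$ subpaths of length at most $R$. Replace each by its chosen geodesic word, at a cost of $O(R)$ old cells. By Section 7, the resulting word is filled by $O(n/R)$ relators of the presentation on $B_{LR}$. Each old relator costs $O(R)$ old cells, and each new relator costs at most three new cells. This proves (12).

For a finite $V\subset\bar G$, let $H_\rho(V)\supset V$ be the set of vertices on geodesics of length at most $3\rho$ with both ends in $V$.

**Lemma 5.** *There is $C_4$, independent of $\rho$ and $R$, such that if $\rho$ is large and $R>6C_3\rho$, then $|H_\rho(V)|\le e^{C_4\rho^{2/3}}|V|$ for all finite $V$.*

*Proof.* Put $\sigma=\lfloor\rho^{2/3}\rfloor$ and $H=H_\rho(V)$. For each $x\in H\setminus V$, choose a geodesic $\eta_x$ through $x$ as in the definition of $H$. At most $\Delta=(3\rho+1)|B_{3\sigma}|$ points lie within $3\sigma$ of $\eta_x$.

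By Turán's bound for independent sets, there is $I\subset H\setminus V$ with $|I|\ge|H\setminus V|/(2\Delta+1)$ and
$$d(x,\eta_y)>3\sigma\qquad\text{for all distinct }x,y\in I.$$
It suffices to show that $|I|\le2|V|$. Suppose not.

Regard the $\eta_x$, $x\in I$, as the edges of a multigraph on $V$. Its cycle space has dimension greater than $|I|/2$. For a cycle $U\subset I$, put $z_U=\sum_{x\in U}\eta_x$. By (12),
$$|c_{\rm new}(z_U)|\le3C_3\rho|I|/R<|I|/2.$$
A $j$-dimensional space of chains projects onto some $j$ coordinates, so it contains a chain whose support has size at least $j$. Hence the linear map $U\mapsto c_{\rm new}(z_U)$ has rank less than $|I|/2$. Choose a non-empty $U$ in its kernel. Then $z_U=\partial c$, where $c$ consists of at most $3C_3\rho|U|$ old cells.

Let $q$ bound the perimeter of old cells, and fix $x\in U$. Each end of $\eta_x$ lies on another geodesic of $U$, so it is more than $3\sigma$ from $x$. For $1\le j\le\sigma$, let $E_j$ be the set of edges between the spheres of radii $j$ and $j+1$ about $x$. Exactly two edges of $z_U$ lie in $E_j$, and they are at distance $2j$.

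Consider the mod 2 incidence graph between $E_j$ and the cells of $c$. The boundary of each cell has an even number of edges in $E_j$. So those two edges are the only vertices of odd degree, and they lie in the same component. Thus at least $2j/q$ cells of $c$ have an edge in $E_j$.

Each cell is counted for at most $q$ values of $j$. So at least $\sigma^2/q^2$ cells of $c$ have a vertex within $\sigma$ of $x$. When $\sigma\ge q$, these families are disjoint for different $x\in U$. Hence $\sigma^2/q^2\le3C_3\rho$, which is false for large $\rho$. ∎

We finish with the standard averaging along geodesics used to prove exactness of hyperbolic groups; compare [BO, §5.3].

Put $C_0=6|B_{2\delta}|$, and fix an integer $t>\max\{2\delta+1,\,6C_0|\Sigma|/\varepsilon\}$. Choose $\rho\ge8t$ large enough for Lemma 5 and for
$$|B_{10t}|\,e^{C_4\rho^{2/3}}\,(1+\varepsilon/|\Sigma|)^{-\lfloor\rho/2\rfloor}\le1/t.$$
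Let $R$ be large, and suppose that (c) fails for $A$.

Then for $v\in A$ and $j<\lfloor\rho/2\rfloor$,
$$|A\cap B(v,j+1)|\ge(1+\varepsilon/|\Sigma|)\,|A\cap B(v,j)|.$$
Let $V\subset A$ be maximal with pairwise distances greater than $\rho$. The balls of radius $\lfloor\rho/2\rfloor$ about its points are disjoint, so $|V|\le(1+\varepsilon/|\Sigma|)^{-\lfloor\rho/2\rfloor}|A|$.

Call $v\in A$ *good* if $d(v,H_\rho(V))\ge10t$. By Lemma 5 and the choice of $\rho$, at most $|A|/t$ points of $A$ are not good.

For each $u\in A$, choose a geodesic $\alpha_u$ of length at most $\rho$ from $u$ to $V$. For good $v$ and $0\le j\le t+1$, define the vertex set
$$T(v,j)=\bigcup_{u\in A,\ d(u,v)\le j}\alpha_u([2t,3t]).$$
For such $u$, complete $\alpha_u$ and $\alpha_v$ to a geodesic quadrilateral. The side joining their ends in $V$ lies in $H_\rho(V)$. The perimeter is at most $6\rho<\kappa R$, so the quadrilateral lifts to $G$ and is $2\delta$-slim.

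A point of $\alpha_u([2t,3t])$ is more than $2\delta$ from the side $[u,v]$ and from $H_\rho(V)$. So it is within $2\delta$ of $\alpha_v([0,5t])$. Therefore
$$t\le|T(v,j)|\le C_0t.$$

Set $\xi_v=\sum_{j=1}^t1_{T(v,j)}$ for good $v$, and $\xi_v=0$ otherwise. If $v,v'$ are good and adjacent, then $T(v,j)$ and $T(v',j)$ both lie between $T(v,j-1)$ and $T(v,j+1)$. Telescoping gives $\|\xi_v-\xi_{v'}\|_1\le2C_0t$. At most $|\Sigma||A|/t$ edges in $A$ have an end that is not good, and each contributes at most $C_0t^2$. Hence
$$\sum_{\text{edges }vv'\text{ in }A}\|\xi_v-\xi_{v'}\|_1\le3C_0|\Sigma|\,t\,|A|,\qquad\sum_{v\in A}\|\xi_v\|_1\ge\tfrac12t^2|A|.$$

For $x\in\bar G$ and $j\ge1$, let $F_{x,j}=\{v\in A:\xi_v(x)\ge j\}$. The two sums above equal $\sum_{x,j}|\partial_AF_{x,j}|$ and $\sum_{x,j}|F_{x,j}|$. So some non-empty $F=F_{x,j}$ satisfies
$$|\partial_AF|\le\frac{6C_0|\Sigma|}t|F|\le\varepsilon|F|.$$
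Since $F\subset B(x,4t)$, its diameter is at most $8t\le\rho$. This contradicts the choice of $A$, and completes the proof of Theorem C. ∎
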